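\documentclass[a4paper]{amsart}
\usepackage{amssymb,mathrsfs}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\sN}{\mathscr{N}}
\newcommand{\sQ}{\mathscr{Q}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\et}{\text{\'et}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\an}{\mathrm{an}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Fitt}{Fitt}
\DeclareMathOperator{\dlog}{dlog}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\title[Finiteness of integral Hodge cohomology]{Finiteness of integral Hodge cohomology without semistable reduction}
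\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth, proper analytic space over a complete, algebraically closed non-archimedean field of any characteristic. The differential forms of K\"ahler seminorm less than one make up an integral sheaf, defined without reference to a model. We prove that its cohomology, torsion included, is almost finitely generated. For $p$-adic $X$ we deduce a bound for the torsion in \'etale cohomology, with no hypothesis on the reduction. We also show that the K\"ahler seminorm is determined by its values at divisorial points.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Huber, Kebekus and Kelly \cite{HKK} study differential forms in positive characteristic by working with all birational models at once. A theorem of Gabber and Ramero on valuation rings takes the place of resolution of singularities. The cohomology groups that arise in such an approach are limits over infinitely many models, and a basic difficulty is to show that they are finite. This paper proves a finiteness theorem of that kind in non-archimedean geometry, where the missing input is semistable reduction.

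Let $C$ be a complete, algebraically closed, non-trivially valued non-archimedean field, with ring of integers $\cO$ and maximal ideal $\fm$. On a Berkovich space $X$ over $C$, every differential form has a K\"ahler seminorm $\|\omega\|_x$ at every point \cite{Tem}. Let $\sF^n\subset\Omega^n_X$ be the sheaf of forms whose seminorm is everywhere less than one. We call
$$
H^{i,n}(X):=H^i(X,\sF^n)
$$
the \emph{integral Hodge cohomology} of $X$. An $\cO$-module $M$ is \emph{almost finitely generated} if, for every $c\in\fm$, the module $cM$ lies in a finitely generated submodule of $M$.

The following are the main results.

\begin{thm}[Finiteness]\label{main}
Let $X$ be smooth and proper over $C$, and let $i,n\ge0$.
\begin{enumerate}
\item\label{main1} The $\cO$-module $H^{i,n}(X)$ is almost finitely generated, and $H^{i,n}(X)\otimes_\cO C=H^i(X,\Omega^n_X)$.
\item\label{main2} If $X$ has a smooth, proper formal model $\mathfrak X$, then $H^{i,n}(X)=\fm\otimes_\cO H^i(\mathfrak X,\Omega^n_{\mathfrak X})$.
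\end{enumerate}
\end{thm}

For $n=0$, this says that the cohomology of $\sO^+$ in the analytic topology of the adic space $X^\ad$ is almost finitely generated.

Now suppose that $C\supset\bQ_p$, with $v(p)=1$, and that $X$ has pure dimension $d$. Write $h^{a,b}$ for the Hodge number $\dim H^a(X,\Omega^b_X)$ and $T^{a,b}$ for the torsion submodule of $H^{a,b}(X)$. Let $t^{a,b}$ be the least integer $g$ such that, for some $c\in\cO$ with $v(c)<1/(2d+2)$, the module $cT^{a,b}$ lies in a submodule generated by $g$ elements. This number is finite by Theorem~\ref{main}.

\begin{thm}[Torsion in \'etale cohomology]\label{etale}
For every smooth, proper $X$ of pure dimension $d$ over $C\supset\bQ_p$,
$$
\dim H^i_\et(X,\bF_p)\le\sum_{a+b=i}\bigl(h^{a,b}+t^{a,b}+t^{a+1,b}\bigr).
$$
In particular, if all $T^{a,b}$ are killed by an element of valuation less than $1/(2d+2)$, then $H^*_\et(X,\bZ_p)$ is torsion-free.
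\end{thm}

A point $z$ of a $d$-dimensional space is \emph{divisorial} if the residue field of $\cH(z)$ has transcendence degree $d$ over that of $C$.

\begin{thm}[Divisorial points suffice]\label{div}
Let $X$ be smooth over $C$, let $\omega\in\Omega^n(X)$ and $x\in X$. Then $\|\omega\|_x$ is the infimum, over the neighbourhoods $N$ of $x$, of $\sup\{\|\omega\|_z: z\in N\text{ divisorial}\}$.
\end{thm}

\subsection{Comparison to known results}

For $n=0$, Bartenwerfer \cite{Bar79} proved that the higher cohomology of a smooth affinoid is killed by a nonzero constant. Merici, R\"ulling and Saito \cite{MRS} use this to construct birationally invariant lattices in the cohomology of the structure sheaf. A bound on the exponent does not control the number of generators of the torsion, and that control is the main point of Theorem~\ref{main}. The almost finiteness theorems of Scholze \cite{Sch13} and Zavyalov \cite{Zav} concern the \'etale and finer topologies, where perfectoid covers are available. They are statements about different cohomology groups.

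Bounds for \'etale torsion in terms of the cohomology of a model are due to Bhatt, Morrow and Scholze \cite{BMS} in the case of good reduction, and to \v{C}esnavi\v{c}ius and Koshikawa \cite{CK} in the semistable case. Theorem~\ref{etale} is less precise than their results, but it applies to every smooth, proper space.

Theorem~\ref{div} is a non-archimedean counterpart of the comparison between discrete and general valuation rings studied in \cite{HKK,HK}. Temkin's results on the extremal values of the seminorm \cite{Tem} require residue characteristic zero or a semistable model.

Perry and Schreieder \cite{PS} sketch a proof of resolution of singularities in large characteristic, and report an anonymous Lean proof in every positive characteristic. Resolution of varieties over a field does not by itself provide semistable models over $\cO$. We use neither result.

\subsection{Outline of the paper}

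Section~\ref{sec:not} fixes notation. Section~\ref{sec:disc} computes integral Hodge cohomology of a polydisc, by a residue argument modelled on that of Bass and Tate \cite{BT}. Section~\ref{sec:jac} constructs models whose Jacobian ideal is nearly the unit ideal along a given valuation. It uses the key polynomials of MacLane \cite{Mac}, and the almost finiteness of integral closures as in \cite[\S6.3]{GR}.

In Section~\ref{sec:charts} we project these models onto a polydisc and transport cohomology by traces, in the manner of \cite{Bar79} and \cite{LS}. Section~\ref{sec:fin} passes from local to global by repeated refinement of coverings, as in \cite[\S5]{Sch13}. Section~\ref{sec:et} combines finiteness with prismatic cohomology \cite{BS}.

\subsection{Open problems}

Our statements hold up to arbitrarily small errors, and we do not remove these errors. We do not prove that $H^{i,n}(X)$ is almost isomorphic to a finitely generated module, nor any form of semistable reduction. For the same reason, the paper does not decide whether the cdh- and dvr-differentials of \cite{HKK} agree. It would also be desirable to have Serre duality for integral Hodge cohomology.

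\section{Notation and Conventions}\label{sec:not}

\subsection{Global assumptions}

Analytic spaces are good, strictly $C$-analytic Berkovich spaces, and sheaves live on the underlying topological space. \emph{Smooth} means quasi-smooth and without boundary. We write $\bD^d$ for the closed unit polydisc, $K^\circ$ for the valuation ring of a real-valued field $K$, and $\pi$ for a nonzero element of $\fm$. Unless indicated otherwise, differentials are taken over $C$ or $\cO$.

\subsection{Almost finitely generated modules}

\begin{lem}\label{sub}
Let $N$ be a submodule of an $\cO$-module generated by $g$ elements, and let $c\in\fm$. Then $cN$ lies in a submodule of $N$ generated by $g$ elements.
\end{lem}

\begin{proof}
We may assume $N\subset\cO^g$. For $g=1$, take an element of $N$ of nearly maximal absolute value. In general, write $c=c_1c_2$ with $c_1,c_2\in\fm$, project to the last coordinate and use induction.
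\end{proof}

Almost finitely generated modules are therefore closed under subquotients and extensions. Bounded submodules of $C^g$ are almost finitely generated.

\subsection{The K\"ahler seminorm}

For a germ $\omega\in\Omega^n_{X,x}$, set
$$
\|\omega\|_x:=\inf\max_j|f_{j0}(x)\cdots f_{jn}(x)|,
$$
where the infimum runs over all expressions $\omega=\sum_jf_{j0}\,df_{j1}\wedge\dots\wedge df_{jn}$ in germs. This is upper semicontinuous in $x$ and does not increase under pull-back. We have $\|dg\|_x\le|g(x)|$, and so $\|\dlog g\|_x\le1$ if $g(x)\ne0$. The same formula defines a seminorm on $\Omega^n_K$ for every real-valued field $K\supset C$. We use three known facts.

\begin{fact}[{\cite[Theorems~6.5.8 and 6.5.20]{GR}}]\label{fGR}
For every extension $\cO\subset V$ of valuation rings, the cotangent complex $L_{V/\cO}$ is a flat module in degree zero.
\end{fact}

In particular $\Omega^n_{K^\circ}\subset\Omega^n_K$, and the forms of seminorm less than one are the elements of $\fm\Omega^n_{K^\circ}$.

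\begin{fact}[{\cite[\S\S5--6]{Tem}}]\label{fT}
Let $K\supset C$ be a dense subfield of $\cH(x)$. The completions of $\Omega^n_{X,x}$ and of $\Omega^n_K$ are canonically isometric.
\end{fact}

Consequently, the stalk of $\Omega^n/\sF^n$ at $x$ depends only on $\cH(x)$. The formation of this sheaf commutes with restriction to affinoid domains.

\begin{fact}[{\cite{Bar82}, \cite[Theorem~3.15]{vdP}}]\label{fB}
Over any complete, non-trivially valued non-archimedean field, the sheaf $\sF^0$ of functions of absolute value less than one has no higher cohomology on a closed unit polydisc.
\end{fact}

The references work with the rigid site. There is no difference, because $\sO$ and the overconvergent sheaf $\sO/\sF^0$ have the same cohomology in both settings \cite{dJvdP}. The same remark identifies $H^{i,0}(X)$ with $H^i(X^\ad,\fm\sO^+)$ for compact $X$.

\subsection{Traces}

\begin{lem}\label{trace}
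Let $(X,x)\to(Y,y)$ be a finite \'etale morphism of germs. Then $\|\Tr\omega\|_y\le\|\omega\|_x$ for every $\omega\in\Omega^n_{X,x}$.
\end{lem}

\begin{proof}
By Fact~\ref{fT} and scaling, it suffices to show $\Tr(\Omega^n_{E^\circ})\subset\Omega^n_{F^\circ}$ for a finite separable extension $E/F$ of complete fields over $C$. A given element of $\Omega^n_{E^\circ}$ comes from a finite free $F^\circ$-subalgebra $\Lambda\subset E^\circ$ that spans $E$. Consider antisymmetrisation followed by the transfer in Hochschild homology over $\cO$,
$$
\Omega^n_\Lambda\to HH_n(\Lambda)\to HH_n(F^\circ)=\Omega^n_{F^\circ}.
$$
The last equality follows from Fact~\ref{fGR} and the Hochschild--Kostant--Rosenberg filtration. After inverting $\pi$, this composition is the trace. Indeed, $HH_*(E)=E\otimes_FHH_*(F)$, and the transfer is $HH_*(F)$-linear and equal to the trace in degree zero.
\end{proof}

\section{Integral forms on a polydisc}\label{sec:disc}

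\begin{prop}\label{disc}
We have $H^b(\bD^d,\sF^n)=0$ for $b>0$. For a global $n$-form on $\bD^d$, the following are equivalent: it is a section of $\sF^n$; its seminorm at the Gauss point is less than one; its coefficients lie in $\fm\langle t_1,\dots,t_d\rangle$.
\end{prop}

\begin{proof}
Let $\sN^n=\bigoplus_I\sF^0\,dt_I\subset\sF^n$ and $\sQ^n_d=\sF^n/\sN^n$. By Fact~\ref{fB}, the vanishing will follow from $R\Gamma(\bD^d,\sQ^n_d)=0$. By Fact~\ref{fT}, the sheaf $\sQ^n_d$ does not change if germs on $\bD^d$ are replaced by germs on $\bA^d$ at points of $\bD^d$. We make this replacement for the rest of the proof.

Let $q:\bD^d\to\bD^{d-1}$ forget the last coordinate $y=t_d$. Fix $s\in\bD^{d-1}$ and put $F=\cH(s)$. The fibre $\Delta=q^{-1}(s)$ is the closed unit disc over $F$.

\subsubsection*{Step 1: Sections over the fibre}
A form near $\Delta$ is a convergent series
$$
\omega=\sum_{j\ge0}(\omega_j+\omega'_j\wedge dy)\,y^j,
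$$
whose coefficients are forms near $s$. At the Gauss point $\gamma$ of $\Delta$, we claim that
\begin{equation}\label{gauss}
\|\omega\|_\gamma=\max_j\max\bigl(\|\omega_j\|_s,\|\omega'_j\|_s\bigr).
\end{equation}
By Fact~\ref{fT}, this is a statement about polynomial forms over $F(y)$. The ring $F(y)^\circ$ is the localisation of $F^\circ[y]$ at the primitive polynomials. Hence $\Omega^n_{F(y)^\circ}=M\otimes F(y)^\circ$ with $M=\Omega^n_{F^\circ}\oplus\Omega^{n-1}_{F^\circ}dy$. A primitive polynomial is not a zerodivisor on $((M\otimes F)/M)[y]$, and \eqref{gauss} follows.

Iterating \eqref{gauss} proves the three equivalences in the proposition. It also shows that $\omega\in\sF^n(\Delta)$ if and only if all its coefficients have seminorm less than one at $s$. All but finitely many coefficients lie in the corresponding sheaf $\sN$, so
\begin{equation}\label{push}
q_*\sF^n/q_*\sN^n=\bigoplus_{j\ge0}\bigl(\sQ^n_{d-1}\oplus\sQ^{n-1}_{d-1}\bigr).
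\end{equation}

\subsubsection*{Step 2: Vanishing of $H^1(\Delta,\sF^0)$}
The set $\Delta$ has a basis of affinoid neighbourhoods in $\bA^d$, so $H^1(\Delta,\sO)=0$. The restriction of $\sO/\sF^0$ to $\Delta$ is the analogous sheaf of the $F$-analytic disc. By Fact~\ref{fB}, its global sections are represented by polynomials in $y$. Their coefficients can be lifted to germs at $s$, because the values of such germs are dense in $F$. Thus $H^1(\Delta,\sF^0)=0$, and hence $H^1(\Delta,\sN^n)=0$.

\subsubsection*{Step 3: Reduction to logarithmic forms}
The space $\Delta$ is an inverse limit of finite trees. Cut these trees at interior points of edges. This shows that every open cover of $\Delta$ is refined by a finite cover by closed connected sets, any two of which meet in at most one point, and no three of which meet. Therefore $\Delta$ has cohomological dimension at most one. Moreover, $H^1(\Delta,\sF^n)$ is generated by the images of the Mayer--Vietoris maps for decompositions $\Delta=A\cup B$ into closed sets with $A\cap B=\{\eta\}$.

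To prove $H^1(\Delta,\sF^n)=0$, we must therefore show
\begin{equation}\label{MV}
\sF^n_\eta=\sF^n(A)+\sF^n(B).
\end{equation}
By Step 2, we may work modulo $\sN^n_\eta$.

An element of $\sF^n_\eta$ is a sum of terms $f_0\,df_1\wedge\dots\wedge df_n$ with all $|f_i(\eta)|<1$. Write $df_i=(1+f_i)\dlog(1+f_i)$. Rational functions are dense in the functions on a rational neighbourhood of $\eta$, and differentiation is continuous there. Modulo $\sN^n_\eta$, we are thus reduced to forms
$$
f\varpi,\qquad \varpi=\dlog g_1\wedge\dots\wedge\dlog g_n,
$$
where $|f(\eta)|<1$ and the $g_i\in C[t_1,\dots,t_d]$ do not vanish at $\eta$. We may also replace $g_i$ by $g_i+\alpha_iy+\beta_i$, for small general constants $\alpha_i,\beta_i\in C$. Then the images of the $g_i$ in $F[y]$ are separable and pairwise coprime.

\subsubsection*{Step 4: Removing poles}
Let $a\in\Delta$ be a zero of one of these polynomials $g=g_i$, and let $\theta\in\sF^{n-1}_a$. We construct a section $\tau$ of $\sF^n$ over $\Delta\setminus\{a\}$ such that $\theta\wedge\dlog g-\tau$ extends to an element of $\sF^n_a$.

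The hypersurface $\{g=0\}$ is \'etale over $\bA^{d-1}$ at $a$. So a neighbourhood $Z$ of $a$ in this hypersurface is finite \'etale over a neighbourhood $S$ of $s$, with $a$ the only point over $s$. On $Z\times\bA^1$, let $w=y-y|_Z$, and set
$$
\tau:=\Tr_{Z\times\bA^1/S\times\bA^1}\bigl(\theta|_Z\wedge\dlog w\bigr).
$$
Over $\Delta$, the function $w$ vanishes only at the diagonal point $a'$, which lies over $a$. By Lemma~\ref{trace}, every other point contributes a form of seminorm less than one to $\tau$.

At $a'$, the projection to $S\times\bA^1$ is \'etale with trivial residue extension. It is therefore a local isomorphism \cite[Theorem~3.4.1]{Ber}. Near $a'$ write $g=uw$ with $u$ a unit, and $\theta=\theta|_Z+w\theta'+dw\wedge\theta''$. Then
$$
\theta\wedge\dlog g-\theta|_Z\wedge\dlog w=\theta\wedge\dlog u+\theta'\wedge dw.
$$
The right side is regular. It has seminorm less than one at $a'$, because $\|dw\|_{a'}=0$. So $\tau$ has the required properties.

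\subsubsection*{Step 5: End of proof}
By Step 2, write $f=f_A-f_B$ with $f_A\in\sF^0(A)$ and $f_B\in\sF^0(B)$. Apply Step 4 to each pole of $f_A\varpi$ on $A$ and to each pole of $f_B\varpi$ on $B$. Let $\tau$ be the sum of the resulting forms. Then $f_A\varpi-\tau\in\sF^n(A)$ and $f_B\varpi-\tau\in\sF^n(B)$. Their difference at $\eta$ is $f\varpi$, which proves \eqref{MV}.

By topological proper base change, $\sF^n$ and $\sN^n$ have no higher direct images under $q$. So $Rq_*\sQ^n_d$ is the sheaf \eqref{push}. Cohomology on a compact space commutes with direct sums, and $\sQ^n_0=0$. Induction on $d$ gives $R\Gamma(\bD^d,\sQ^n_d)=0$.
\end{proof}

\section{Models with nearly trivial Jacobian}\label{sec:jac}

Let $K/C$ be a finitely generated extension of transcendence degree $d$, with a real absolute value extending that of $C$. A \emph{model} of $K$ is a finitely generated $\cO$-subalgebra $Z\subset K^\circ$ with fraction field $K$. Being flat, it is finitely presented over $\cO$.

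A finitely presented torsion $K^\circ$-module has the form $\bigoplus K^\circ/(c_i)$. Its \emph{content} $\prod|c_i|$ is multiplicative in short exact sequences. Let $J(Z)$ be the content of the torsion submodule of $\Omega_Z\otimes_ZK^\circ$. Equivalently, $J(Z)$ is the largest absolute value of an element of the Jacobian ideal $\Fitt_d\Omega_Z$. It does not change if we invert elements of absolute value one.

\begin{prop}\label{jac}
For every finite set $S\subset K^\circ$ and every real number $\theta<1$, there is a model $Z\supset S$ with $J(Z)>\theta$.
\end{prop}

We prove this along a tower of fields. The following lemma handles finite extensions.

\begin{lem}\label{finite}
Let $E/F$ be a separable extension of degree $m$ between fields as above. Let $W$ be the integral closure of $F^\circ$ in $E$, and let $0\ne c\in\fm$.
\begin{enumerate}
\item Every finite subset of $W$ lies in a finite free $F^\circ$-subalgebra $\Lambda=\bigoplus_{i=1}^mF^\circ e_i$ of $W$ with $cW\subset\Lambda$.
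\item For such a $\Lambda$, let $R$ be a model of $F$ so large that $Z=\bigoplus Re_i$ is a ring. Then $J(Z)\ge|c|^{2m}J(R)$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose a basis of $E$ inside $W$ whose discriminant is within a factor $|c|^2$ of the supremum. By Cramer's rule, its $F^\circ$-span contains $cW$. The algebra generated by this basis and the given set is finite and torsion-free over $F^\circ$, hence free. This proves (1).

For (2), put $M=\Omega_{\Lambda/F^\circ}\otimes_\Lambda E^\circ$ and let $D:\Lambda\to M$ be the canonical derivation. The map $w\mapsto cD(cw)$ is a derivation $W\to M$ that restricts to $c^2D$ on $\Lambda$. It extends to the localisation $E^\circ$ of $W$. Hence $c^2$ kills the kernel of $M\to\Omega_{E^\circ/F^\circ}$.

Consider the exact sequence
$$
\Omega_R\otimes E^\circ\xrightarrow{u}\Omega_Z\otimes E^\circ\to M\to0,
$$
and let $T_R$ and $T_Z$ be the torsion submodules of the first two terms. By separability, $u$ is injective after tensoring with $E$. So $T_Z/u(T_R)$ embeds in $M$, and it is generated by at most $m$ elements. By Fact~\ref{fGR}, the module $T_Z$ maps to zero in $\Omega_{E^\circ}$. Thus $T_Z/u(T_R)$ is killed by $c^2$, and its content is at least $|c|^{2m}$.
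\end{proof}

\begin{proof}[Proof of Proposition~\ref{jac}]
\leavevmode

\subsubsection*{Step 1: The tower}
Choose a maximal family $y_1,\dots,y_s\in K$ of the following kind. Some of its members have absolute values that are independent modulo $|C^\times|$. The others have absolute value one and algebraically independent residues. Adding small multiples of other elements does not affect these properties, so we may assume that the $dy_i$ are linearly independent. Complete the family to a separating transcendence basis.

The proposition is trivial for $C$. By Lemma~\ref{finite}, it passes to finite separable extensions, since elements of $E^\circ$ are quotients $w/w'$ with $w,w'\in W$ and $|w'|=1$. It remains to pass from a field $F$ in the tower to $K=F(y)$.

\subsubsection*{Step 2: The monomial case}
Suppose that $y$ is one of $y_1,\dots,y_s$. If $y$ has transcendental residue, then $K^\circ$ is a localisation of $F^\circ[y]$, and $J(R[y])=J(R)$.

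Otherwise, each nonzero polynomial in $y$ has a unique dominant term. So $S$ lies in a localisation of a ring generated over $F^\circ$ by finitely many monomials $ay^i$, with $i\in\bZ$ and $|ay^i|<1$. Choose $c,c'\in C$ such that $u=y/c$ and $w=c'/y$ have absolute values just below one. Then these monomials lie in $F^\circ[u,w]$. The relation $uw=c'/c$ shows $J(R[u,w])\ge|u|J(R)$. In both cases we conclude by taking $R$ large, with $J(R)$ close to one.

\subsubsection*{Step 3: A key polynomial}
In the remaining case, $y$ defines a point of type 1 or 4 on the affine line over a completed algebraic closure of $\widehat F$. Such a point has a basis of neighbourhoods consisting of open discs. Choose one such disc, of radius $r$, that contains no zero of the numerators and denominators of the nonzero elements of $S$.

In this disc, choose a point $a$ of minimal degree $m$ over $\widehat F$. After a small perturbation of its minimal polynomial $\phi$, we may assume that $\phi$ is separable and has coefficients in $F$. It stays irreducible over $\widehat F$, by minimality of $m$. Put $E=F(a)$; then $E^\circ$ is the integral closure of $F^\circ$.

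Let $\|\cdot\|_r$ be the Gauss norm of radius $r$ centred at $a$, and put $\epsilon_0=|y-a|/r<1$. For $g\in F[y]$ we have
\begin{equation}\label{close}
|g(y)-g(a)|\le\epsilon_0\|g\|_r.
\end{equation}
If $g$ has no zero in the disc, then $\|g\|_r=|g(a)|=|g(y)|$. This applies to all nonzero polynomials of degree less than $m$. For $b\in E$, let $\sigma(b)$ be the polynomial of degree less than $m$ with value $b$ at $a$. Then $\sigma$ is $F$-linear and $\|\sigma(b)\|_r=|b|$.

By \eqref{close}, we can choose $\rho\in C$ such that $T=\phi/\rho$ satisfies $|T(y)|<1<\|T\|_r$. Put $\kappa=1/\|T\|_r$. Every polynomial has a unique expansion $g=\sum\sigma(b_j)T^j$, and
\begin{equation}\label{expand}
|b_j|\le\kappa^j\|g\|_r.
\end{equation}
Indeed $|b_0|=|g(a)|\le\|g\|_r$, and induction applies to $(g-\sigma(b_0))/T$.

\subsubsection*{Step 4: Lifting a model of $E$}
Write the nonzero elements of $S$ as $g/g'$, and multiply numerator and denominator by $\sigma(1/g'(a))$. Then $\|g\|_r\le1$ and $\|g'\|_r=|g'(y)|=1$.

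Put $\epsilon=\max(\theta,\epsilon_0,|T(y)|)<1$. Choose $c\in\fm$ with $|c|\ge\kappa$ and $|c|^{2m}>\epsilon$. Take $\Lambda=\bigoplus F^\circ e_i$ as in Lemma~\ref{finite}, containing the expansion coefficients of all $g$ and $g'$. For $b,b'\in\Lambda$, inequality \eqref{expand} gives
$$
\sigma(b)\sigma(b')=\sigma(bb')+\sigma(b'')T,\qquad b''\in cE^\circ\subset\Lambda.
$$
For a large model $R$ of $F$, the module $Z=\bigoplus_iR[T]\,\sigma(e_i)$ is therefore a ring containing all $g$ and $g'$. It is a model of $K$. Evaluation at $a$ identifies $Z/(T)$ with $Z'=\bigoplus Re_i$. By Lemma~\ref{finite}, we can choose $R$ so that $J(Z')>\epsilon$.

The kernel of $\Omega_Z\otimes Z'\to\Omega_{Z'}$ is generated by $dT$. Hence the image of the Jacobian ideal of $Z$ contains that of $Z'$. So the Jacobian ideal of $Z$ has an element $z$ with $|z(a)|>\epsilon$. Expanding $z$ in powers of $T$ and using \eqref{close}, we find $|z(y)-z(a)|\le\epsilon$. Thus $|z(y)|>\epsilon\ge\theta$. Inverting the denominators $g'$ completes the proof.
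\end{proof}

\section{Finite charts}\label{sec:charts}

\subsection{Transport of integral forms}

\begin{defi}
A \emph{chart} $(U,f,\delta)$ consists of a quasi-smooth affinoid $U$ of pure dimension $d$, a finite morphism $f:U\to\bD^d$, and a function $\delta=\sum_{i=1}^ra_ib_i$. Here the $a_i$ and $b_i$ are power-bounded, and
$$
e=\sum a_i\otimes b_i\in\sO(U)\otimes_{\sO(\bD^d)}\sO(U)
$$
is required to annihilate the kernel of the multiplication map.
\end{defi}

The morphism $f$ is flat, since it is a finite map between regular spaces of the same dimension.

\begin{lem}\label{factor}
For every chart, there are $\sO_{\bD^d}$-linear maps
$$
f_*\Omega^n_U\xrightarrow{\alpha}(\Omega^n_{\bD^d})^{\oplus r}\xrightarrow{\beta}f_*\Omega^n_U,\qquad\beta\bigl((\theta_i)_i\bigr)=\sum a_if^*\theta_i,
$$
with $\beta\alpha=\delta^{n+2}$ and
\begin{equation}\label{est}
\|\alpha_i(\omega)\|_z\le\max_{f(u)=z}\|\omega\|_u\quad\text{for all }z\in\bD^d.
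\end{equation}
In particular, for $b>0$, the function $\delta^{n+2}$ kills $H^b(U,\sF^n)$ and $H^b(U,\sF^n/\pi\sF^n)$.
\end{lem}

\begin{proof}
View $e$ as an element of a finite projective algebra over the first tensor factor. It acts by zero on the kernel of multiplication and by $\delta$ on the quotient. So its trace is $\delta$. Since $e(1\otimes g)=e(g\otimes1)$, we obtain
\begin{equation}\label{noether}
\sum a_i\Tr(b_ig)=\delta g\quad\text{for all }g\in f_*\sO_U.
\end{equation}

The function $\delta$ kills $\Omega_{U/\bD^d}$, so $f$ is \'etale wherever $\delta\ne0$. On a component of $U$ where $\delta$ is not identically zero, $f^*\Omega^n_{\bD^d}\to\Omega^n_U$ is injective, and $\delta^n\omega$ has a unique preimage $\omega'$. On the other components, put $\omega'=0$. Define $\alpha_i(\omega)=\Tr(b_i\delta\omega')$, taking the trace of the coefficients. Then \eqref{noether} gives $\beta\alpha=\delta^{n+2}$.

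The germ of $\alpha_i(\omega)$ at $z$ is a sum of contributions from the points $u$ over $z$. If $\delta(u)\ne0$, Lemma~\ref{trace} bounds the contribution by $\|\omega\|_u$. If $\delta(u)=0$, the coefficients of $b_i\delta\omega'$ lie in the maximal ideal at $u$. Their traces vanish at $z$, so the contribution has seminorm zero. This proves \eqref{est}.

Thus $\alpha$ and $\beta$ preserve the sheaves $\sF^n$. The last assertion follows from Proposition~\ref{disc}, because $f_*$ is exact.
\end{proof}

\subsection{Existence of charts}

\begin{lem}\label{minors}
Let $B=\cO\langle x_1,\dots,x_m\rangle/I$ be flat over $\cO$, with quasi-smooth generic fibre $U$ of pure dimension $d$. Let $g_1,\dots,g_{m-d}\in I$. Every maximal minor of $(\partial g_j/\partial x_k)$ is an $\cO$-linear combination of functions $\delta$ belonging to charts $(U,f,\delta)$. In these charts, $a_i,b_i\in B$ and $f$ is given by $\cO$-linear forms in the $x_k$.
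\end{lem}

\begin{proof}
Let $P$ be a $d\times m$ matrix over $\cO$. If its reduction is general, Noether normalisation on the special fibre shows that $t=Px$ makes $B$ finite over $A=\cO\langle t\rangle$. Let $\ell_1,\dots,\ell_m$ be the series $g_j$ together with the $d$ linear forms. Write
$$
\ell_j(x)-\ell_j(x')=\sum_kc_{jk}(x,x')(x_k-x'_k).
$$
The left sides vanish in $B\otimes_AB$. By Cramer's rule, $e=\det(c_{jk})$ kills every $x_k-x'_k$ there. So $e$ defines a chart, with $\delta=\det(\partial\ell_j/\partial x_k)$.

By Laplace expansion, $\delta$ pairs the vector of minors of $(\partial g_j/\partial x_k)$ with the Pl\"ucker vector of $P$. The Pl\"ucker vectors of general matrices span $\bigwedge^d\cO^m$, because their reductions span over the infinite residue field. The lemma follows.
\end{proof}

\begin{prop}\label{charts}
Let $N$ be an open neighbourhood of a point $x$ in a smooth space, and let $0<\theta<1$. There are a chart $(U,f,\delta)$, a point $x'\in U$ and a morphism $h:U\to N$ with the following properties.
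\begin{enumerate}
\item We have $h(x')=x$, and $h$ is a local isomorphism at $x'$.
\item We have $|\delta(x')|>\theta$, and all coordinates of $f(x')$ have absolute value less than one.
\item The map $h$ sends the points over the Gauss point of $\bD^d$ to divisorial points.
\end{enumerate}
\end{prop}

\begin{proof}
\leavevmode

\subsubsection*{Step 1: Algebraisation of the germ}
Near $x$, choose an \'etale map to $\bA^d$. The image of $x$ lies over the generic point of a subvariety of $\bA^d$, say of dimension $l$. Compose with \'etale coordinates adapted to this subvariety. We obtain an \'etale map to $\bA^l\times\bA^{d-l}$ that sends $x$ to $(z,0)$, where $z$ lies over the generic point of $\bA^l$.

By Krasner's lemma, $\cH(x)$ is the completion of a finite separable extension $K$ of $C(t_1,\dots,t_l)$. By \cite[Theorem~3.4.1]{Ber}, the germ at $x$ is isomorphic to the germ of $Y^\an\times\bA^{d-l}$ at $(y,0)$. Here $Y$ is a smooth affine variety with function field $K$, and $y$ is given by the absolute value of $K$.

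Shrink $Y$ if necessary. We can then choose a finite set $S$ of generators of $\sO(Y)$, all of absolute value less than one at $y$, such that
$$
\{|s|\le1\text{ for all }s\in S\}\times(\text{a small closed polydisc})
$$
is identified with a subset of $N$.

\subsubsection*{Step 2: Choice of a model}
Proposition~\ref{jac} gives a model $\cO[S,z_1,\dots,z_k]$ with $J>\sqrt\theta$. Replace each $z_i$ by $\lambda z_i$, where $\lambda\in\fm$. Rescaling the relations changes a given Jacobian minor by a fixed power of $\lambda$. If $|\lambda|$ is close to one, the new model $Z$ therefore still has a Jacobian minor $\Delta$ with $|\Delta(y)|>\sqrt\theta$.

Choose $c\in\cO$ with $0<|c|<|\Delta(y)|$, and put
$$
B_0=Z[c/\Delta][T_1,\dots,T_{d-l}].
$$
This algebra has smooth generic fibre, and $\Delta^2$ is one of its Jacobian minors. Let $U$ be the generic fibre of its $\pi$-adic completion. Rescaling the $T_i$ gives a morphism $h:U\to N$, induced by a birational morphism of varieties.

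At the point $x'=(y,0)$, all generators of $B_0$ have absolute value less than one, and the birational morphism is a local isomorphism. This proves (1). Lemma~\ref{minors} provides a chart with $|\delta(x')|\ge|\Delta(y)|^2>\theta$, which gives (2). Points over the Gauss point are divisorial. They therefore lie over the generic point of the variety, where $h$ preserves residue fields. This proves (3).
\end{proof}

\subsection{First applications}

\begin{proof}[Proof of Theorem~\ref{div}]
One inequality is upper semicontinuity. For the other, suppose that $\|\omega\|_z<1$ at all divisorial points $z$ of a neighbourhood $N$. By scaling, it suffices to deduce $\|\omega\|_x\le1$.

Take a chart as in Proposition~\ref{charts}. By \eqref{est}, each $\alpha_i(h^*\omega)$ has seminorm less than one at the Gauss point. By Proposition~\ref{disc}, it is a section of $\sF^n$. Applying $\beta$ gives $\theta^{n+2}\|\omega\|_x<1$. Now let $\theta$ tend to one.
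\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}\,(\ref{main2})]
Let $\operatorname{Spf}B\subset\mathfrak X$ be affine, with generic fibre $U$. The Jacobian ideal of $B$ is the unit ideal. So the functions $\delta^{n+2}$ from Lemma~\ref{minors} generate the unit ideal of $B$. Lemma~\ref{factor} and Proposition~\ref{disc} then give $R\Gamma(U,\sF^n)=\fm\widehat\Omega^n_B$.

The functor $U\mapsto R\Gamma(U,\sF^n)$ satisfies descent for finite affinoid covers. Indeed, $\Omega^n$ does by Tate's theorem. The sheaf $\Omega^n/\sF^n$ does because it commutes with restriction to affinoid domains, which are closed subsets. Since $\fm$ is flat, the assertion follows from the \v Cech complex of a finite affine cover of $\mathfrak X$.
\end{proof}

\section{Finiteness}\label{sec:fin}

Fix $n$, and write $\sF=\sF^n$ and $\sG=\sF/\pi\sF$.

\subsection{The local statement}

\begin{prop}\label{local}
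Let $N$ be an open neighbourhood of a point $x$ in a smooth space, and let $0\ne c\in\fm$. There is an open set $N'$, with $x\in N'\subset N$, that has the following properties.
\begin{enumerate}
\item For $b>0$, the restriction maps on $H^b(-,\sF)$ and $H^b(-,\sG)$ from $N$ to $N'$ are killed by $c$.
\item The image of $c\,\sG(N)$ lies in a finitely generated submodule of $\sG(N')$.
\item For every affinoid domain $A\subset N'$, the image of $\sF(N)$ in $\Omega^n(A)$ is bounded.
\end{enumerate}
\end{prop}

\begin{proof}
Apply Proposition~\ref{charts} with $\theta^{n+2}>|c|$. Let $N'$ be a neighbourhood of $x$ that $h$ identifies with a neighbourhood of $x'$. Choose it so small that $|c/\delta^{n+2}|<1$ on $N'$, and that the coordinates $t_j$ of $f$ are bounded on $N'$ by a constant less than one. Restriction from $N$ to $N'$ factors through $U$, so (1) follows from Lemma~\ref{factor}.

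For a section $\omega$ of $\sF$ or $\sG$ over $N$, the same lemma gives
$$
c\,\omega|_{N'}=\frac{c}{\delta^{n+2}}\sum_ia_if^*\alpha_i(h^*\omega).
$$
By Proposition~\ref{disc}, each $\alpha_i(h^*\omega)$ is represented by a form with coefficients in $\fm\langle t\rangle$. This proves (3). Monomials $t^\nu$ of large degree contribute sections of $\pi\sF$ on $N'$. So the image in (2) lies in the span of finitely many sections $(c/\delta^{n+2})a_it^\nu dt_I$.
\end{proof}

\subsection{Proof of Theorem~\ref{main}\,(\ref{main1})}

The space $X$ is compact and $\sF[1/\pi]=\Omega^n$. This gives the assertion about $H^{i,n}(X)\otimes C$. Fix $i$ and $0\ne c\in\fm$.

\subsubsection*{Step 1: Refinements}
Let $\mathfrak U=(U_k)$ be a finite open cover. We construct a finite refinement such that, for each nonempty intersection of its members, restriction from the corresponding intersection $U_I$ factors through a set $N'$ as in Proposition~\ref{local}.

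Choose compact sets $K_k\subset U_k$ whose interiors cover $X$. For each $x$, choose an index $r(x)$ and an open neighbourhood $V_x\subset K_{r(x)}$. Require that $V_x$ meets only those $K_k$ that contain $x$. Require also that, for each of the finitely many sets $U_I\ni x$, it lies in the set $N'$ attached to $x\in U_I$.

Suppose that $V_{x_0}\cap\dots\cap V_{x_a}\ne\emptyset$. Then $x_0\in U_I$ for $I=(r(x_0),\dots,r(x_a))$, and the intersection lies in the corresponding $N'$. So a finite subcover of $(V_x)$ is as required.

Starting with $\mathfrak U_0=\{X\}$, we iterate this to get covers $\mathfrak U_0,\dots,\mathfrak U_{i+1}$. Each has a \v Cech spectral sequence $E_1^{a,b}=\prod H^b(U_I,-)$, converging to the cohomology of $X$. Let $\Phi^a_k$ be the filtration on $H^i$ induced by $\mathfrak U_k$. It satisfies $\Phi^0_k=H^i$, $\Phi^{i+1}_k=0$ and $\Phi^a_k\subset\Phi^a_{k+1}$.

\subsubsection*{Step 2: Finiteness modulo $\pi$}
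Consider the sheaf $\sG$. By Proposition~\ref{local}, on every term $E_1^{a,b}$, the image of $c$ times the refinement map lies in a finitely generated module. Apply Lemma~\ref{sub} to the image of the permanent cycles. We obtain finitely generated submodules $M_a\subset H^i(X,\sG)$ with
$$
c^2\Phi^a_a\subset M_a+\Phi^{a+1}_{a+1}\qquad(0\le a\le i).
$$
Hence $c^{2i+2}H^i(X,\sG)\subset\sum M_a$. The exponent does not depend on the covers, and $c$ was arbitrary. So $H^i(X,\sG)$ is almost finitely generated, for every $i$ and every choice of $\pi$.

\subsubsection*{Step 3: Boundedness}
Now consider $H=H^i(X,\sF)$. Proposition~\ref{local}\,(1) gives $c\Phi^a_a\subset\Phi^{a+1}_{a+1}$ for $a<i$. So every element of $c^iH$ is represented by a \v Cech cocycle for $\mathfrak U_i$ with values in $\sF$.

Refine $\mathfrak U_i$ by finitely many affinoid domains whose interiors cover $X$. The \v Cech complex $P^\bullet$ of $\Omega^n$ for these domains consists of Banach spaces. By Kiehl's theorem \cite{Kie}, it has finite-dimensional cohomology. Choose a bounded open $\cO$-subcomplex $L^\bullet\subset P^\bullet$ consisting of sections of $\sF$. By the open mapping theorem, $H^i(L^\bullet)$ has bounded torsion and bounded image in $H^i(X,\Omega^n)$.

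Restriction to the interiors defines a map $H^i(L^\bullet)\to H$, which is an isomorphism after inverting $\pi$. By Proposition~\ref{local}\,(3) and compactness, the cocycles for $\mathfrak U_i$ restrict to a bounded subset of $P^i$. So the image of $H^i(L^\bullet)$ contains $\pi^kc^iH$ for some $k$. It follows that $H$ also has bounded torsion and bounded image in $H^i(X,\Omega^n)$.

\subsubsection*{Step 4: End of proof}
The torsion-free quotient of $H$ is a bounded submodule of a finite-dimensional vector space. For large $k$, the torsion of $H$ is $H[\pi^k]$, which is a quotient of $H^{i-1}(X,\sF/\pi^k\sF)$. Both modules are almost finitely generated, the second by Step 2. Hence so is $H$. \qed

\section{Torsion in \'etale cohomology}\label{sec:et}

In this section $C\supset\bQ_p$, and $X$ is smooth and proper of pure dimension $d$. Let $\xi$ generate the kernel of $A_{\mathrm{inf}}\to\cO$. Then $\cO^\flat/\xi=\cO/p$, and we normalise the valuation of $\cO^\flat$ by $v(\xi)=1$.

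\subsection{Counting generators}

For a module $P$ and $s>0$, let $\mu_s(P)$ be the least $g$ such that, for some $c$ with $v(c)<s$, the module $cP$ lies in a submodule generated by $g$ elements. This number is invariant under almost isomorphisms. By Lemma~\ref{sub}, it does not increase on passing to subquotients. If $P$ is an extension of $P''$ by $P'$, then
\begin{equation}\label{subadd}
\mu_{s'+s''}(P)\le\mu_{s'}(P')+\mu_{s''}(P'').
\end{equation}

\subsection{Prismatic cohomology}

For a quasi-compact admissible formal $\cO$-scheme $\mathfrak Y$, let $M(\mathfrak Y)$ be its derived prismatic cohomology over $A_{\mathrm{inf}}$, reduced modulo $p$. This is a derived $\xi$-complete complex of $\cO^\flat$-modules with a Frobenius-semilinear endomorphism $\varphi$. We use the following results of \cite[Construction~7.6, Theorem~9.1, Lemma~9.2]{BS}.
\begin{itemize}
\item The complex $M(\mathfrak Y)/\xi$ has a functorial, exhaustive, increasing filtration. Its graded pieces are $R\Gamma(\mathfrak Y,\bigwedge^bL_{(\mathfrak Y/p)/(\cO/p)})[-b]$ for $b\ge0$.
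\item The complex $M(\mathfrak Y)[1/\xi]^{\varphi=1}$ computes the \'etale $\bF_p$-cohomology of the generic fibre.
\item The functor $M\mapsto M[1/\xi]^{\varphi=1}$ commutes with colimits of derived $\xi$-complete complexes with Frobenius.
\end{itemize}

\subsection{Proof of Theorem~\ref{etale}}

Let $M$ be the derived $\xi$-completion of the colimit of the $M(\mathfrak Y)$, taken over all admissible blow-ups $\mathfrak Y$ of a formal model of $X$. Then
$$
M[1/\xi]^{\varphi=1}=R\Gamma_\et(X,\bF_p).
$$

\subsubsection*{Step 1: The complex $M/\xi$}
The ringed space $(X^\ad,\sO^+/p)$ is the limit of the $\mathfrak Y/p$, cf.\ \cite[Theorem~2.22]{Sch12}. Its stalks are reductions modulo $p$ of valuation rings over $\cO$. By Fact~\ref{fGR}, the complex $M/\xi$ therefore has a filtration with graded pieces $R\Gamma(X^\ad,\Omega^b_{\sO^+}/p)[-b]$, where the differentials are algebraic and taken over $\cO$.

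We compare these pieces with $\sF^b/p$. Let $q:X^\ad\to X$ be the natural map, and let $\mathscr R=\cO+\sF^0$, a sheaf of rings on $X$. There are maps
$$
q^{-1}\Omega^b_{\mathscr R}/p\to\Omega^b_{\sO^+}/p\qquad\text{and}\qquad\fm\otimes\Omega^b_{\mathscr R}/p\to\sF^b/p.
$$
At points over $x\in X$, all these stalks map almost isomorphically to $\Omega^b_{\cH(x)^\circ}/p$. For $\sF^b/p$ this is Fact~\ref{fT}. For the others, the rings modulo $p$ are almost isomorphic to $\cH(x)^\circ/p$, and differentials preserve almost isomorphisms.

Since $q^{-1}$ preserves cohomology \cite{dJvdP}, the $b$-th graded piece is almost isomorphic to $R\Gamma(X,\sF^b/p)[-b]$. It is almost zero for $b>d$. By Theorem~\ref{main}, every $H^j(M/\xi)$ is almost finitely generated.

\subsubsection*{Step 2: Finiteness of $M$}
The module $H=H^j(M)$ is derived $\xi$-complete, and $H/\xi H$ embeds in $H^j(M/\xi)$. So for $c\in\cO^\flat$ with $0<v(c)<1$, there is a finitely generated $N\subset H$ with $cH\subset N+\xi H$.

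Put $Q=H/N$. The module $cQ$ is derived complete and satisfies $cQ=(\xi/c)\,cQ$. It vanishes by the derived Nakayama lemma. Thus $H$ is almost finitely generated.

Let $r_j$ be the dimension of $H^j(M)[1/\xi]$ over the algebraically closed field $C^\flat$. On this space, $\varphi-1$ is surjective, and its kernel has $\bF_p$-dimension at most $r_j$. It follows that
$$
\dim H^i_\et(X,\bF_p)\le r_i.
$$

\subsubsection*{Step 3: Counting}
Let $L$ be the torsion-free quotient of $H^i(M)$. We claim that $\mu_1(L/\xi L)\ge r_i$. Otherwise $c'L\subset N+\xi L$, with $v(c')<1$ and $N$ generated by fewer than $r_i$ elements.

Choose a free submodule $L_0\subset L$ of rank $r_i$ with $cL\subset L_0$, where $v(cc')<1$. Then $cc'L_0\subset cN+\xi L_0$. There is a surjective linear form on $L_0$ that vanishes on $cN$. Applying it gives $cc'\in\xi\cO^\flat$, a contradiction.

The module $L/\xi L$ is a subquotient of $H^i(M/\xi)$. By Step 1, the latter is filtered, up to almost isomorphism, by subquotients of the modules $H^a(X,\sF^b/p)$ with $a+b=i$ and $0\le b\le d$. Each of these is an extension of $T^{a+1,b}[p]$ by $H^{a,b}(X)/p$. There are at most $2d+2$ pieces in all. With $s=1/(2d+2)$, inequality \eqref{subadd} yields
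$$
r_i\le\mu_1\bigl(H^i(M/\xi)\bigr)\le\sum_{a+b=i}\Bigl(\mu_s\bigl(H^{a,b}(X)\bigr)+t^{a+1,b}\Bigr).
$$
The torsion-free quotient of $H^{a,b}(X)$ is a bounded submodule of a vector space of dimension $h^{a,b}$. Lemma~\ref{sub} therefore gives $\mu_s(H^{a,b}(X))\le h^{a,b}+t^{a,b}$. This proves the inequality of the theorem.

Finally, the groups $H^i_\et(X,\bZ_p)$ are finitely generated \cite{Sch13}, of rank $\sum_{a+b=i}h^{a,b}$ by \cite[Theorem~13.3]{BMS}. If all $t^{a,b}$ vanish, the universal coefficient sequence shows that they are torsion-free. \qed

\end{document}
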